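\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{{\rm D}}
\newcommand{\DD}{{\rm D}^2}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{normalization}{Normalization}

\begin{document}

\title[A sharp surface gravity gap for static metrics]{A Hessian estimate and a sharp surface gravity gap \\ for three-dimensional static metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

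\begin{abstract}
Borghini and Mazzieri proved that a compact static vacuum metric with positive cosmological constant is de Sitter if all its normalized surface gravities are at most $1$. In dimension three and for connected boundary, we raise this threshold to its optimal value: the surface gravity of any other solution is at least $\sqrt3$, with equality only for a quotient of the Nariai solution. For arbitrary boundary we raise it to a universal constant larger than $1$. We also show that, except on de Sitter, a horizon of largest surface gravity is a stable minimal surface. This proves the cosmic no-hair conjecture of Boucher, Gibbons and Horowitz for unstable horizons. The main tool is a sharp Hessian estimate for the static potential, which needs no assumption on the horizons and has a counterpart for negative cosmological constant.
\end{abstract}

\maketitle

\noindent\textsc{MSC (2020): 35B50, 53C21, 53C24, 83C57.}

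\section{Introduction}

In what follows $(M,g)$ is a smooth connected Riemannian manifold of dimension three, not necessarily orientable, and $\D$ is its Levi-Civita connection.

\subsection{Static Einstein system.}
A triple $(M,g,u)$, with $u$ smooth on $M$ and positive in the interior, is a \emph{static solution} with cosmological constant $\Lambda$ if
\begin{equation}\label{eq:static}
u\,\Ric=\DD u+\Lambda\,u\,g\,,\qquad \Delta u=-\Lambda\,u\,.
\end{equation}
Equivalently, the metrics $\pm u^2d\tau^2+g$ are Einstein with constant $\Lambda$. We use the following standard facts (see \cite{Amb,MzH}). The scalar curvature of $g$ is $2\Lambda$, and $g,u$ are analytic in the interior. If $u=0$ on $\pa M$, each component of $\pa M$, called a \emph{horizon}, is totally geodesic. On it $|\D u|$ is a positive constant, called its \emph{surface gravity}.

\subsection{Setting and main results (case $\Lambda>0$).}
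We consider the problem
\begin{equation}\label{eq:pb}
\text{\eqref{eq:static} holds with $\Lambda=3$,}\qquad\text{$M$ is compact,}\qquad u=0\ \text{ on }\pa M\neq\emptyset\,.
\end{equation}

\begin{normalization}
We scale $u$ so that $\max_Mu=1$, and we write $\kappa=\max_{\pa M}|\D u|$ for the largest surface gravity.
\end{normalization}

The \emph{de Sitter solution} is the unit hemisphere with its height function, and has $\kappa=1$. The \emph{Nariai solution}
\[
M=[0,\pi/\sqrt3\,]\times\Sph^2,\qquad g=dr^2+\tfrac13\,g_{\Sph^2}\,,\qquad u=\sin(\sqrt3\,r)
\]
has $\kappa=\sqrt3$. Its quotient by $(r,\theta)\mapsto(\pi/\sqrt3-r,-\theta)$ has connected boundary. Besides the Schwarzschild--de Sitter family, solutions with three or more horizons are now known \cite{LR,McC,Ozu}.

The Monotonicity-Rigidity Theorem of Borghini and Mazzieri \cite[Theorem 1.1]{BM} assumes $\kappa\le1$. It yields the estimate $|\D u|^2\le1-u^2$ and the monotonicity of certain integrals over the level sets of $u$. They deduced that a three-dimensional solution with connected boundary and $\kappa\le1$ is de Sitter. In \cite[Theorem 2.1]{BM1} they showed that $\kappa\le1$ characterizes de Sitter in every dimension and for any boundary. To our knowledge, the bound $1$ has not been improved since.

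Behind these results lies the cosmic no-hair conjecture of Boucher, Gibbons and Horowitz \cite{BGH}, which predicts that de Sitter is the only simply connected solution of \eqref{eq:pb} with connected boundary. Such a solution has $|\pa M|\le4\pi$ \cite{BGH,Shen}, and Ambrozio \cite[Theorem D]{Amb} proved that a counterexample has $|\pa M|<4\pi/3$. The recent work of Farias \cite{Far} leaves two types of possible counterexamples, according to whether the horizon is stable or unstable as a minimal surface. The axisymmetric case follows from the uniqueness of toric Einstein metrics on $\Sph^4$ \cite{BL,CD,LS}.

Our first theorem holds for every solution. The trace of \eqref{eq:hess} is $|\D u|^2\le\kappa^2-u^2$, so it contains the gradient estimate of \cite{BM} in dimension three.

\begin{theorem}[Monotonicity-Rigidity Theorem]\label{thm:main}
Every solution of \eqref{eq:pb} satisfies
\begin{equation}\label{eq:hess}
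2u\,\DD u\,\le\,\big(\kappa^2-3u^2-|\D u|^2\big)\,g\,.
\end{equation}
Moreover, with $w=\kappa^2-u^2-|\D u|^2$, the following hold.
\begin{itemize}
\item[(i)] Along the flow of $\D u$, the function $uw$ is nondecreasing and $w/u^2$ is nonincreasing.
\item[(ii)] If equality holds in \eqref{eq:hess} on a nonzero vector at an interior point, then the solution is de Sitter or is covered by the Nariai solution.
\item[(iii)] Unless the solution is de Sitter, every horizon with surface gravity $\kappa$ is a stable minimal surface, of area at most $4\pi/3$.
\end{itemize}
\end{theorem}

Our main application is the optimal form of the uniqueness theorem of \cite{BM}.

\begin{theorem}[Sharp Gap Theorem]\label{thm:gap}
For a solution of \eqref{eq:pb} with connected boundary, exactly one of the following holds.
\begin{itemize}
\item[(i)] The solution is de Sitter, and $\kappa=1$.
\item[(ii)] The solution is covered by the Nariai solution, and $\kappa=\sqrt3$.
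\item[(iii)] We have $|\D u|^2+3u^2<\kappa^2$ in the interior of $M$. In particular, $\kappa>\sqrt3$.
\end{itemize}
\end{theorem}

A gap persists for any number of horizons. This improves \cite[Theorem 2.1]{BM1} in dimension three.

\begin{theorem}\label{thm:eps}
There is a universal constant $\ep_0>0$ such that every solution of \eqref{eq:pb} with $\kappa\le1+\ep_0$ is de Sitter.
\end{theorem}

\begin{remark}
Two questions remain open. We expect that in Theorem \ref{thm:eps} the hypothesis $\kappa<\sqrt3$ suffices, but our $\ep_0$ is not explicit. Also, we do not settle the conjecture of \cite{BGH} in full: we cannot exclude a simply connected solution in case {\rm(iii)} of Theorem \ref{thm:gap}.
\end{remark}

\subsection{Setting and main result (case $\Lambda<0$).}
Let $\Lambda=-3$. As in \cite{BM}, suppose that $M$ is the interior of a compact manifold $\overline M$, that $1/u$ is a smooth defining function for $\pa\overline M$, and that $u^{-2}g$ extends to a smooth metric on $\overline M$.

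\begin{theorem}\label{thm:neg}
In this setting $u^2-|\D u|^2$ extends smoothly to $\overline M$. If $k$ is its minimum on $\pa\overline M$, then
\[
\big(|\D u|^2+k\big)\,g\,\le\,u\,\DD u\,\le\,\tfrac12\big(3u^2-|\D u|^2-k\big)\,g\qquad\text{in }M .
\]
In particular, if $k\ge0$, then $u$ is convex and $g$ has nonpositive sectional curvature.
\end{theorem}

Both inequalities are equalities on the anti-de Sitter solution. Their trace, $|\D u|^2\le u^2-k$, contains the gradient estimate proved in \cite{BM} under the assumption $k\ge\min_Mu^2$.

\subsection{Strategy of the proof.}
The difference of the two sides of \eqref{eq:hess} is a Codazzi tensor. This is a rewriting of the classical expression for the Cotton tensor of a static metric (see \cite{Amb}); a similar tensor exists on three-dimensional gradient Ricci solitons (see \cite{CMM}). We show that its least eigenvalue obeys a minimum principle. For this we use the Berger--Simons formula and, as in Andrews' refinement \cite{And} of Hamilton's tensor maximum principle, a test vector with a carefully chosen derivative.

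By \eqref{eq:hess}, the critical points with $u>\kappa/\sqrt3$ are nondegenerate maxima. The Euler form of the planes tangent to the level sets of $u$ gives a divergence-free field $Z$, which has flux $4\pi$ into each of these maxima, and flux at most $4\pi$ through a connected boundary. The other critical points contribute with unknown signs. In the spirit of Robinson's divergence identity \cite{Rob}, we modify $Z$ so that it becomes smooth at these points and has nonpositive divergence. This leads to Theorem \ref{thm:gap}.

For Theorem \ref{thm:eps}, we show that if $\kappa$ is close to $1$, then the Einstein metric $u^2d\tau^2+g$ has almost maximal volume. A second horizon would produce a very short closed geodesic. We rule this out by a variant of Cheeger's closed geodesic argument, using the curvature bound contained in \eqref{eq:hess}.

\subsection{Summary.}
Section \ref{sec:cons} lists consequences of the main results. Section \ref{sec:cod} introduces the Codazzi tensor, and Section \ref{sec:main} proves Theorems \ref{thm:main} and \ref{thm:neg}. The two vector fields are studied in Section \ref{sec:id}, and the gap theorems are proved in Section \ref{sec:gap}.

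\section{Consequences}\label{sec:cons}

We identify symmetric tensors with endomorphisms, and functions with multiples of the identity. For a static solution put $A=\Lambda g-\Ric$. Then
\begin{equation}\label{eq:A}
\DD u=-uA\,,\qquad \tr A=\Lambda\,,\qquad \langle Ae,e\rangle=\sec(e^\perp)\quad\text{for }|e|=1\,.
\end{equation}

\subsection{The curvature of $M$.}
Inequality \eqref{eq:hess} bounds the eigenvalues of $A$ from below. Since their sum is $3$, it also bounds them from above.

\begin{corollary}\label{cor:sec}
The sectional curvatures of a solution of \eqref{eq:pb} satisfy
\[
\tfrac12\big(|\D u|^2+3u^2-\kappa^2\big)\,\le\,u^2\sec\,\le\,\kappa^2-|\D u|^2 .
\]
In particular, $|\sec|\le\kappa^2/u^2$.
\end{corollary}

\subsection{The geometry of $\pa M$.}
The next statement is a pointwise version of Ambrozio's area gap. It eliminates the unstable type of counterexample in \cite{Far}.

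\begin{corollary}[Uniqueness Theorem]
Consider a solution of \eqref{eq:pb} with connected boundary. If $\pa M$ is unstable, or more generally if its Gauss curvature is less than $3$ at some point, then the solution is de Sitter.
\end{corollary}

\begin{proof}
Suppose that the solution is not de Sitter. By Theorem \ref{thm:gap}, the function $|\D u|^2+3u^2$ attains its maximum $\kappa^2$ at every point of $\pa M$. Its gradient is $2u\,\Ric(\D u)$, so $\Ric(\nu,\nu)\le0$ for the unit normal $\nu$. Hence $\pa M$ is stable, and its Gauss curvature $3-\Ric(\nu,\nu)$ is at least $3$.
\end{proof}

In \cite{BM1,BM2} a horizon is said to be \emph{of cosmological type} if its surface gravity is less than $\sqrt3$, and in \cite{BM2} such horizons are conjectured to be unstable. Theorem \ref{thm:gap} confirms this for connected boundary, since the only such horizon is then the equator of the de Sitter solution.

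\section{A formulation of the problem in terms of a Codazzi tensor}\label{sec:cod}

\subsection{The minimum principle.}
In this subsection $\Lambda$ is arbitrary. For a constant $m$, set
\[
\cB_m=\tfrac12\big(m-\Lambda u^2-|\D u|^2\big)\,g-u\,\DD u\,,\qquad a=\D u/u\,.
\]
By \eqref{eq:A}, we have $\D a=-A-a\otimes a$.

\begin{lemma}\label{le:cod}
The tensor $\cB=\cB_m$ is Codazzi, that is, $\D\cB$ is totally symmetric. Moreover,
\begin{equation}\label{eq:dtr}
\D\tr\cB=(3\cB-\tr\cB)\,a\,.
\end{equation}
\end{lemma}

\begin{proof}
At a given point, take an orthonormal basis with $Ae_i=A_ie_i$, and let $\{i,j,l\}=\{1,2,3\}$. This basis diagonalizes the curvature operator, so the Ricci identity reads
\[
(\D_i\DD u)e_j-(\D_j\DD u)e_i=A_l\,(u_je_i-u_ie_j)\,.
\]
The function $F=\frac12(m-\Lambda u^2-|\D u|^2)$ has $F_i=u(A_i-\Lambda)u_i=-u(A_j+A_l)u_i$. Therefore
\[
(\D_i\cB)e_j-(\D_j\cB)e_i=\big(F_i+u(A_j+A_l)u_i\big)e_j-\big(F_j+u(A_i+A_l)u_j\big)e_i=0\,.
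\]
Finally, $\tr\cB=3F+\Lambda u^2$ has gradient $u(3A-\Lambda)\D u$, and $3\cB-\tr\cB=u^2(3A-\Lambda)$.
\end{proof}

\begin{proposition}\label{prop:min}
Let $b_1\ge b_2\ge b_3$ be the eigenvalues of $\cB$. If $b_3$ attains its infimum at an interior point of $M$, then $b_3$ is constant and $b_2\equiv b_3$.
\end{proposition}

\begin{proof}
Fix an interior point $p$ and an orthonormal eigenbasis of $\cB$ there. Put $d_j=b_j-b_3\ge0$ and $d=d_1+d_2$, so that $A_j=A_3+d_j/u^2$. Choose a unit vector field $E$ near $p$ such that, at $p$,
\[
E=e_3\,,\qquad \D_1E=a_3e_1\,,\qquad \D_2E=a_3e_2\,,\qquad \D_3E=0\,.
\]
The smooth function $f=\cB(E,E)$ satisfies $f\ge b_3$, with equality at $p$. We compute at $p$, where $f_j=\D_j\cB_{33}$. Lemma \ref{le:cod} gives $\D_3\tr\cB=-d\,a_3$ and, differentiating \eqref{eq:dtr},
\[
\DD_{33}\tr\cB=3\langle a,\D f\rangle+d\,a_3^2+d\,(A_3+a_3^2)\,.
\]
The Berger--Simons formula for Codazzi tensors (see \cite[Chapter 16]{Bes}) then yields
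\[
(\Delta\cB)_{33}=\DD_{33}\tr\cB+\sum_{j=1,2}\sec(e_3,e_j)\,(b_3-b_j)=3\langle a,\D f\rangle+2d\,a_3^2-\frac{2d_1d_2}{u^2}\,,
\]
because the sum equals $-A_2d_1-A_1d_2$. The Codazzi equation also gives $\D_1\cB_{13}+\D_2\cB_{23}=-d\,a_3-f_3$. Differentiating $f-b_3(p)=(\cB-b_3(p)g)(E,E)$ twice, we obtain
\begin{equation}\label{eq:barrier}
\Delta f=(\Delta\cB)_{33}-4a_3(d\,a_3+f_3)+2d\,a_3^2=3\langle a,\D f\rangle-4a_3f_3-\frac{2d_1d_2}{u^2}\,.
\end{equation}
Thus, at every interior point, $b_3$ has a smooth upper barrier with $\Delta f\le3|a||\D f|$ at that point. Since $a$ is locally bounded, the Hopf--Calabi strong minimum principle \cite{Cal} shows that $b_3$ is constant. Each barrier $f$ then has a local minimum at its base point, and \eqref{eq:barrier} forces $d_1d_2=0$, that is, $d_2=0$.
\end{proof}

\subsection{Rescaled quantities (case $\Lambda>0$).}
For a solution of \eqref{eq:pb} we take $\cB=\cB_{\kappa^2}$, so that \eqref{eq:hess} means $\cB\ge0$, and $\tr\cB=\frac32w$. In the interior of $M$ define
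\begin{gather*}
\eta=\frac{\kappa^2-3u^2-|\D u|^2}{2u^2}=\frac{w}{2u^2}-1\,,\qquad B=u^{-2}\cB=A+\eta\,,\\
K=3+2\eta\,,\qquad P=|a|^2,\qquad L=K+P=\kappa^2/u^2 .
\end{gather*}
Let $\sigma,\sigma_2,\sigma_3$ be the elementary symmetric functions of the eigenvalues of $B$. Put $S=\sigma-B$, and let $C=\cof B$ be the cofactor tensor. Then
\begin{equation}\label{eq:alg}
\sigma=3+3\eta=K+\eta\,,\qquad BS+C=\sigma_2\,,\qquad CB=\sigma_3\,,\qquad\cof A=C-\eta S+\eta^2 .
\end{equation}
From \eqref{eq:dtr} and $\D a=\eta-B-a\otimes a$ we get
\begin{equation}\label{eq:grad}
\D(uw)=2\cB\,\D u\,,\qquad \D\eta=-Sa\,,\qquad \D L=-2La\,,\qquad \D P=2(S-L)a\,.
\end{equation}
Since $\cB$ is Codazzi, its Newton tensors $\tr\cB-\cB=u^2S$ and $\cof\cB=u^4C$ are divergence free. Contracting them with $\D a$ gives
\begin{equation}\label{eq:div}
\begin{gathered}
\dv a=-3-P\,,\qquad \dv(Sa)=2\sigma\eta-2\sigma_2-3\langle Sa,a\rangle\,,\\
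\dv(Ca)=\eta\sigma_2-3\sigma_3-5\langle Ca,a\rangle\,.
\end{gathered}
\end{equation}
The second identity can be written as
\begin{equation}\label{eq:eta}
\Delta\eta+3\langle a,\D\eta\rangle=2\sigma_2-2\sigma\eta\,.
\end{equation}
Where $\D u\neq0$ we write $\nu=\D u/|\D u|$. On $\pa M$ this is the inner unit normal.

\begin{lemma}\label{le:bdry}
Let $\Sigma$ be a horizon with surface gravity $\kappa$. Then $\eta$ and $B$ extend smoothly to $\Sigma$. On $\Sigma$ we have $B\nu=\sigma\nu$ and $\pa_\nu\eta=0$, and $K$ is the Gauss curvature of $\Sigma$.
\end{lemma}

\begin{proof}
Both $w$ and $\D w=2u(A-1)\D u$ vanish on $\Sigma$, so $w/u^2$ is smooth up to $\Sigma$. Restricting $u\,\D\eta=-S\,\D u$ to $\Sigma$ gives $S\nu=0$. Hence $\langle A\nu,\nu\rangle=\sigma-\eta=K$, which is the Gauss curvature because $\Sigma$ is totally geodesic. Multiplying \eqref{eq:eta} by $u$ and restricting to $\Sigma$ gives $\pa_\nu\eta=0$.
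\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:neg}}\label{sec:main}

\subsection{The Hessian estimate and monotonicity.}
On $\pa M$ we have $\cB=\frac12(\kappa^2-|\D u|^2)g\ge0$. By Proposition \ref{prop:min}, $\cB\ge0$ on $M$, which is \eqref{eq:hess}. Hence $S\ge0$, and (i) follows from \eqref{eq:grad}. The same proposition shows that either $B>0$ throughout the interior, or $\cB$ has rank at most one everywhere.

\subsection{Rigidity.}
Under the hypothesis of (ii) the second alternative holds, so $\sigma_2\equiv0$. By \eqref{eq:eta}, the function $\sigma\ge0$ solves $\Delta\sigma+3\langle a,\D\sigma\rangle+6\eta\sigma=0$. By the strong maximum principle, either $\sigma\equiv0$ or $\sigma>0$ in the interior. If $\sigma\equiv0$, then $A=g$ and $\DD u=-ug$, and the solution is de Sitter by Reilly's version of Obata's theorem \cite{Rei}.

Suppose that $\sigma>0$ in the interior, and let $\Sigma$ be a horizon with surface gravity $\kappa$. By (i), $\sigma$ does not increase along the flow lines leaving $\Sigma$, so $\sigma>0$ on $\Sigma$ too. By Lemma \ref{le:bdry}, near $\Sigma$ we can write $B=\sigma\,e\otimes e$, where $e$ is a smooth unit field equal to $\nu$ on $\Sigma$. For $X,X'\perp e$, the Codazzi equation $(\D_X\cB)(e,X')=(\D_e\cB)(X,X')$ gives $\D_Xe=0$. The function $\phi=\sigma^{-1/3}$ satisfies
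\[
\D\phi=\phi\,Sa/\sigma=\phi\,\big(a-\langle a,e\rangle e\big)\,.
\]
Hence $\DD\phi(X,X')=\eta\,\phi\,\langle X,X'\rangle$ for $X,X'\perp e$. By continuity, the intrinsic Hessian of $\phi$ on $\Sigma$ is $\eta\,\phi\,g_\Sigma$, so its intrinsic gradient $\nabla\phi$ is a conformal vector field.

The Kazdan--Warner identity \cite{BE} states that $\int_\Sigma X(K)=0$ for every conformal field $X$ on a closed surface with Gauss curvature $K$. Since $K=1+\frac23\phi^{-3}$, it gives $\int_\Sigma\phi^{-4}|\nabla\phi|^2=0$. Thus $\phi$ is constant on $\Sigma$, and $\eta=0$ there. As $\D\eta\perp e$, the function $\eta$ vanishes in a collar of $\Sigma$.

In this collar $Sa=0$, so $e=\nu$. Moreover $|\D u|^2=\kappa^2-3u^2$ is a function of $u$, so $\D_ee=0$. Therefore $A=3\,e\otimes e$ is parallel in the collar, and by analyticity $A$ is parallel on $M$. The metric is thus locally the product of a line and a surface of curvature $3$. Along the normal geodesics from $\Sigma$ we have $u=(\kappa/\sqrt3)\sin(\sqrt3\,r)$, so they first return to $\pa M$ at $r=\pi/\sqrt3$. The normal exponential map $[0,\pi/\sqrt3\,]\times\Sigma\to M$ is then a local isometry taking boundary to boundary, hence a covering. This proves (ii).

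\subsection{Stability.}
Suppose that the solution is not de Sitter, and let $\Sigma$ have surface gravity $\kappa$. In both alternatives $\sigma>0$ in the interior, and hence on $\Sigma$ by (i). For $\phi=\sigma^{-1/3}$, formulas \eqref{eq:grad} and \eqref{eq:div} give
\[
\frac{\Delta\phi-\langle a,\D\phi\rangle}{\phi}=2\eta-\frac{2\sigma_2}{\sigma}-\frac{4\langle Sa,Ba\rangle}{\sigma^2}\le2\eta\,.
\]
On $\Sigma$ we have $\pa_\nu\phi=0$ and $\DD u=0$, so $\langle a,\D\phi\rangle$ tends to $\DD\phi(\nu,\nu)$ there. Since $\Ric(\nu,\nu)=3-K=-2\eta$ on $\Sigma$, we conclude that
\[
\Delta_\Sigma\phi+\Ric(\nu,\nu)\,\phi\le0\,.
\]
The Jacobi operator of $\Sigma$ thus has a positive supersolution, and $\Sigma$ is stable. Testing stability with a constant gives $3|\Sigma|\le\int_\Sigma K\le4\pi$. This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{Case $\Lambda<0$.}
By \eqref{eq:A} and the conformal change formula, $2\langle\cB_0e,e\rangle$ is the sectional curvature of $\tilde g=u^{-2}g$ on $e^\perp$, for $|e|=1$. Hence the endomorphism $\cB_0$ extends smoothly to $\overline M$, and so does $\tr\cB_0=\frac32(u^2-|\D u|^2)$. In terms of $v=1/u$ and the connection $\tilde\D$ of $\tilde g$, the Codazzi equation is
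\[
v\big[(\tilde\D_X\cB_0)X'-(\tilde\D_{X'}\cB_0)X\big]=dv(X)\cB_0X'+dv(\cB_0X')X-dv(X')\cB_0X-dv(\cB_0X)X'.
\]
On $\pa\overline M$ the left side vanishes. Taking $X$ normal and $X'$ tangent shows that $\cB_0$ is a multiple of the identity there. So $\cB_{-k}\ge0$ on $\pa\overline M$, and by Proposition \ref{prop:min} on all of $M$. The inequalities $0\le\cB_{-k}\le\tr\cB_{-k}$ are those of Theorem \ref{thm:neg}, and the last assertion follows from \eqref{eq:A}.\qed

\section{Divergence identities}\label{sec:id}

We return to problem \eqref{eq:pb}. At interior points where $\D u\ne0$, set
\[
s=\langle S\nu,\nu\rangle\,,\qquad x=\langle BS\nu,\nu\rangle\,,\qquad c=\langle C\nu,\nu\rangle\,.
\]
These functions are nonnegative by Theorem \ref{thm:main}. By \eqref{eq:alg}, $\sigma_2=x+c$ and $|S\nu|^2=\sigma s-x$. Corresponding eigenvalues of $B,S,C$ satisfy $4C_i\le S_i^2$ and $4B_iS_i\le\sigma^2$, and $\sigma_3=B_iC_i$. Hence
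\begin{equation}\label{eq:amgm}
4c\le|S\nu|^2,\qquad16\,\sigma_3\le\sigma^2s\,.
\end{equation}

\subsection{First identity.}

\begin{lemma}\label{le:Z}
Where $\D u\neq0$, the field $Z=A\nu+P^{-1}(\cof A)\nu$ is divergence free, and $\langle Z,\nu\rangle$ is the Gauss curvature of the level set of $u$.
\end{lemma}

\begin{proof}
The second claim is the Gauss equation. By \eqref{eq:alg}, $Z=|a|^{-3}V$ with
\[
V=Ca-(P+\eta)Sa+(KP+\eta^2)\,a\,.
\]
We have
\begin{equation}\label{eq:T}
\begin{aligned}
T_0&:=P^{-1}\langle V,a\rangle=c-(P+\eta)s+KP+\eta^2,\\
T_1&:=P^{-1}\langle V,Sa\rangle=\sigma c-\sigma_3+(P+\eta)x-\eta Ls\,.
\end{aligned}
\end{equation}
From \eqref{eq:grad}, \eqref{eq:div} and $3=K-2\eta$ we compute
\begin{align*}
\dv V&=(3\eta+2P)\sigma_2-3\sigma_3-5Pc-P|S\nu|^2+P(3P+\eta+4K)s-3L(KP+\eta^2)\\
&=3(T_1-LT_0)=\tfrac32\,P^{-1}\langle\D P,V\rangle\,.
\end{align*}
This says that $\dv Z=0$.
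\end{proof}

\subsection{Second identity.}
At interior points where $\eta>0$, define
\[
y=\frac{\eta}{\sqrt K}\,,\qquad\beta=\frac{\sqrt K}{\sigma}\,,\qquad R=P+y^2,\qquad\psi=\int_0^{|a|/y}\!\frac{t^2\,dt}{(1+t^2)^2}\,,
\]
and
\[
Y=\psi\,Z+\frac{\beta}{R}\,U\,,\qquad U=\frac L2\,Sa-Ca\,.
\]
Since $\psi/|a|^3$ is a smooth function of $P\ge0$ and $y>0$, the field $Y$ is smooth across the critical points of $u$ in $\{\eta>0\}$. Note also that
\begin{equation}\label{eq:psi}
0\le\pi/4-\psi\le y/|a|\,.
\end{equation}

\begin{proposition}\label{prop:Y}
At every interior point where $\eta>0$, $\D u\neq0$ and $B>0$, we have $\dv Y<0$.
\end{proposition}

\begin{proof}
Denote by a prime the derivative in $\eta$. Then $y'=(K-\eta)K^{-3/2}$ and $\beta'/\beta=1/K-3/\sigma$. Put
\begin{align*}
J&=\frac{y+Py'}{\beta}=\frac{\sigma\eta}{K}+\frac{\sigma(K-\eta)}{K^2}\,P\,,\\
\gamma&=R\,\frac{\beta'}{\beta}+2-2yy'=\Big(\frac1K-\frac3\sigma\Big)R+2-\frac{2\eta(K-\eta)}{K^2}\,.
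\end{align*}
By \eqref{eq:grad},
\[
R^2\,\D\psi=P\big[(y+Py')S\nu-yL\nu\big]\,,\qquad R^2\,\D(\beta/R)=\beta\,(2La-\gamma Sa)\,.
\]
Using Lemma \ref{le:Z}, and \eqref{eq:div} for $\dv U$, we find that $\mathcal T=\beta^{-1}R^2\dv Y$ is given by
\begin{equation}\label{eq:calT}
\begin{aligned}
\mathcal T={}&JT_1-\frac{\sigma\eta}{K}LT_0+R\Big[L\sigma\eta-(L+\eta)(x+c)-\tfrac52LPs+3\sigma_3+5Pc\Big]\\
&+P\Big[L^2s-2Lc-\gamma\Big(\tfrac12L(\sigma s-x)-\sigma c+\sigma_3\Big)\Big].
\end{aligned}
\end{equation}

The rest of the proof is algebra at one point. The right side of \eqref{eq:calT} is homogeneous of degree four in $(K,\eta,P,B)$. To determine its sign we divide these quantities by $K$, keeping the same names. As $2\eta<K$, we are reduced to
\begin{gather*}
K=1\,,\qquad0<\eta<\tfrac12\,,\qquad\sigma=1+\eta\,,\qquad L=1+P\,,\qquad R=P+\eta^2,\\
J=\sigma\eta+(1-\eta^2)P\,,\qquad\gamma=2(1-\eta+\eta^2)-(2-\eta)R/\sigma\,.
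\end{gather*}
By \eqref{eq:T}, $\mathcal T$ is affine in $s,x,c,\sigma_3$. Its constant term is $-\sigma\eta LR+RL\sigma\eta=0$, and its coefficients are
\begin{align*}
s:&\quad L\big[-\eta J+\sigma\eta(P+\eta)-\tfrac52RP+LP-\tfrac12\sigma\gamma P\big]=-\tfrac12\sigma LPR\,,\\
x:&\quad J(P+\eta)-R(L+\eta)+\tfrac12\gamma LP=PR\big[1-\eta-(2-\eta)L/(2\sigma)\big]\,,\\
c:&\quad\sigma J-\sigma\eta L-R(L+\eta)+5RP-2LP+\sigma\gamma P=\eta P\,(P-1+2\eta^2)\,,\\
\sigma_3:&\quad-J+3R-\gamma P=(2-\eta)P\,(\eta+R/\sigma)-\eta(1-2\eta)\,.
\end{align*}
Since $\sigma s=|S\nu|^2+x$, the terms in $s$ and $x$ add up to
\[
-\tfrac12LPR\,|S\nu|^2-PR\Big(\frac{3L}{2\sigma}-1+\eta\Big)x\,.
\]
Here the bracket is at least $L\big(\frac3{2\sigma}+\sigma-2\big)\ge(\sqrt6-2)L\ge\frac38L$. By \eqref{eq:amgm}, the term in $c$ is at most $\frac12P^2c\le\frac18LPR\,|S\nu|^2$. So the first three terms add up to at most
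\[
-\tfrac38LPR\,\sigma s\le-6PR\,\sigma_3/\sigma\,,
\]
where we used \eqref{eq:amgm} again and $L\ge1$. Adding the last term,
\begin{align*}
\mathcal T&\le\frac{\sigma_3}{\sigma}\Big[(2-\eta)\eta\sigma P-\eta\sigma(1-2\eta)-(4+\eta)PR\Big]\\
&=\frac{\sigma_3}{\sigma}\Big[\eta(1-2\eta)\big((2+\eta)P-\sigma\big)-(4+\eta)P^2\Big].
\end{align*}
If $0<P\le\frac12$, then $(2+\eta)P\le\sigma$ and the last bracket is negative. If $P\ge\frac12$, it is at most $\frac5{16}P-4P^2<0$, because $\eta(1-2\eta)\le\frac18$. Since $\sigma_3>0$, the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{thm:gap} and \ref{thm:eps}}\label{sec:gap}

\subsection{Counting the high critical points.}

\begin{proposition}\label{prop:count}
Consider a solution of \eqref{eq:pb} whose horizons all have surface gravity $\kappa$, and which is neither de Sitter nor covered by the Nariai solution. Let $\cN$ be the set of critical points of $u$ at which $u\ge\kappa/\sqrt3$. Then $\cN$ is finite and $2\,|\cN|<\chi(\pa M)$.
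\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, $B>0$ in the interior, and by Lemma \ref{le:bdry}, $\eta$ is smooth on $M$. Multiplying \eqref{eq:eta} by $u^3$ and integrating gives $\int_Mu^3\sigma\eta=\int_Mu^3\sigma_2>0$, so $\{\eta>0\}$ is not empty. Regular points of $u$ are dense, because $\Delta u<0$ in the interior. By Proposition \ref{prop:Y}, $\dv Y\le0$ on the interior part of $\{\eta>0\}$, with strict inequality on a dense subset.

The set $\cN$ consists of the critical points with $\eta\le0$. At such a point $A=B-\eta>0$, so it is a nondegenerate maximum of $u$. As the critical set is compact, $\cN$ is finite, and there is $\ep_1>0$ such that $\{\eta\le2\ep_1\}$ contains no other critical point. On this set $|Z|$ is bounded by a multiple of $1+P^{-1}$, and is therefore integrable.

Let $\zeta$ be a smooth function with $\zeta=0$ on $(-\infty,1]$, $\zeta=1$ on $[2,\infty)$ and $0\le\zeta'\le2$. For $0<\ep<\ep_1$, the field
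\[
Y_\ep=\tfrac\pi4Z+\zeta(\eta/\ep)\big(Y-\tfrac\pi4Z\big)
\]
equals $Y$ where $\eta>2\ep$ and $\frac\pi4Z$ where $\eta<\ep$. It is thus smooth in the interior of $M$, away from $\cN$.

We compute its fluxes in the direction $\nu$. Through a small level sphere of $u$ around a point of $\cN$, the flux is $\frac\pi4\cdot4\pi$, by Lemma \ref{le:Z} and the Gauss--Bonnet formula. As $u\to0$ we have $P\to\infty$, so $\langle Z,\nu\rangle\to K$. On $\{\eta\ge\ep\}$ we also have $\psi\to\pi/4$ and $U/R\to-\frac12\D\eta$, which is tangent to $\pa M$ by Lemma \ref{le:bdry}. These limits are uniform, so the flux through $\{u=t\}$ tends to $\frac\pi4\cdot2\pi\chi(\pa M)$ as $t\to0$. Since $\nu$ points away from $\pa M$ and towards the maxima, the divergence theorem gives
\begin{equation}\label{eq:flux}
\frac\pi4\big(4\pi|\cN|-2\pi\chi(\pa M)\big)=\int_M\dv Y_\ep\,.
\end{equation}

By \eqref{eq:grad} and Lemma \ref{le:Z},
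\[
\dv Y_\ep=\zeta(\eta/\ep)\dv Y+\frac{\zeta'(\eta/\ep)}{\ep}\Big[\Big(\frac\pi4-\psi\Big)\langle Z,Sa\rangle-\frac\beta R\langle U,Sa\rangle\Big].
\]
We have $\langle U,Sa\rangle\ge0$, because $C_i\le\frac14\sigma S_i\le\frac12LS_i$. By \eqref{eq:psi}, the first term in the bracket is at most $y\,\sigma|Z|\le\eta\,\sigma|Z|$. Hence
\[
\int_M\dv Y_\ep\le\int_{\{\eta>2\ep\}}\dv Y+4\int_{\{\ep<\eta<2\ep\}}\sigma|Z|\,.
\]
As $\ep\to0$, the last integral tends to zero by dominated convergence. The first integral on the right is negative for small $\ep$, and does not increase as $\ep$ decreases. So the left side of \eqref{eq:flux} is negative.
\end{proof}

\subsection{Connected boundary: proof of Theorem \ref{thm:gap}.}
Suppose that neither (i) nor (ii) holds. Since $\chi(\pa M)\le2$, Proposition \ref{prop:count} gives $\cN=\emptyset$. In other words, $\eta>0$ at every critical point of $u$. The forward flow line of $\D u$ from any interior point accumulates at a critical point, and $\eta$ does not increase along it. Hence $\eta>0$ throughout the interior, which is the inequality in (iii). At a maximum point of $u$ it reads $3<\kappa^2$.\qed

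\subsection{Arbitrary boundary: proof of Theorem \ref{thm:eps}.}
If the statement fails, there is a sequence of solutions, none of them de Sitter, with $\kappa\to1$ (recall that $\kappa\ge1$, since $w\ge0$). We may assume $\kappa<\sqrt3$, so their boundaries are disconnected by Theorem \ref{thm:gap}. We omit the index of the sequence and put $\delta=\kappa^2-1\to0$.

\smallskip\noindent\emph{Step 1: there is a critical point $q$ with $u(q)\to0$.}
Let $u(p)=1$. Then $\eta(p)<0$, so $p$ is a nondegenerate maximum. Let $\Omega_t$ be the component of $\{u>t\}$ containing $p$, and let $t_0$ be the infimum of the $t\in[0,1)$ for which $p$ is the only critical point in $\Omega_t$. For $t_0<t<1$ the set $\overline\Omega_t$ is a smooth ball. Every forward flow line in $\Omega_{t_0}$ tends to $p$, so Theorem \ref{thm:main}-(i) gives
\begin{equation}\label{eq:uw}
0\le uw\le\delta\qquad\text{on }\overline\Omega_{t_0}\,.
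\end{equation}
If $t_0=0$, then $M$ is a ball, which is excluded. Hence $t_0>0$, and $\pa\Omega_{t_0}$ contains a critical point $q$. It is not a local maximum, so $\eta(q)\ge0$, that is, $3t_0^2\le\kappa^2$. Then $w(q)\ge\frac23$, and \eqref{eq:uw} gives $u(q)=t_0\le\frac32\delta$.

\smallskip\noindent\emph{Step 2: $\liminf\int_Mu\ge4\pi/3$.}
Fix $t\in(0,1)$. By \eqref{eq:uw} and $0\le\cB\le\frac32w$, we have $|A-g|\to0$ and $|\D u|^2\to1-t^2$ uniformly on the sphere $\pa\Omega_t$. By Lemma \ref{le:Z} its Gauss curvature tends to $1/(1-t^2)$, so its area tends to $4\pi(1-t^2)$. Thus
\[
3\int_Mu\,\ge\,3\int_{\Omega_t}u\,=\int_{\pa\Omega_t}|\D u|\,\longrightarrow\,4\pi(1-t^2)^{3/2},
\]
and $t$ can be taken arbitrarily small.

\smallskip\noindent\emph{Step 3: minimizing geodesics.}
The metric $\bar g=u^2d\tau^2+g$ on $\R\times{\rm int}(M)$ has Ricci tensor $3\bar g$. The eigenvalues of its curvature operator are those of $A$, so they are bounded in absolute value by $\kappa^2/u^2$, by Corollary \ref{cor:sec}. We claim that $o=(0,q)$ is joined to every point $(\tau_1,q_1)$ of the slab $\{|\tau|<\pi/\kappa\}$ by a minimizing geodesic contained in the slab.

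Say $\tau_1\ge0$. Truncating $\tau$ to $[0,\tau_1]$ does not increase lengths. We may therefore minimize in the compact length space obtained from $[0,\tau_1]\times M$ by collapsing the interval over each point of $\pa M$, and it suffices to show that a minimizer avoids $\pa M$. A path through $z\in\pa M$ is at least as long as the union of two shortest $g$-segments, from $q$ to $z$ in $\{\tau=0\}$ and from $z$ to $q_1$ in $\{\tau=\tau_1\}$. Both are transversal to $\pa M$, since $\pa M$ is totally geodesic. Near $z$ the space is asymptotic to the product of $\R^2$ and a flat sector of angle $|\D u|(z)\,\tau_1<\pi$. So the two segments meet at an angle less than $\pi$, and the path can be shortened. This proves the claim.

\smallskip\noindent\emph{Step 4: volume comparison.}
For a unit vector $\theta$ at $o$, let $\ell(\theta)\le\pi$ be the time for which the geodesic in direction $\theta$ exists, minimizes and stays in the slab. Let $j(r,\theta)$ be the volume density in polar coordinates. By Bishop's inequality, $j/\sin^3r$ is nonincreasing and at most $1$ on $(0,\ell(\theta))$. By Steps 2 and 3,
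\[
\int_{\Sph^3}\int_0^{\ell(\theta)}j\,dr\,d\theta\,\ge\,\frac{2\pi}{\kappa}\int_Mu\,\ge\,\frac{8\pi^2}{3}-o(1)\,=\int_{\Sph^3}\int_0^\pi\sin^3r\,dr\,d\theta-o(1)\,.
\]
The directions with $\bar g(\theta,\pa_\tau)\ge t_0/2$ form a set of fixed positive measure. Among them we can therefore choose $\theta$ with $\ell(\theta)>1$ and $j(1,\theta)/\sin^31\to1$.

Now pass to the metric $t_0^{-2}\bar g$, and let $r\in[0,8]$ be the new arclength on the chosen geodesic. The Killing field $\xi=\pa_\tau$ is a Jacobi field along it, with $|\xi(0)|=1$. Also $\xi'(0)=0$, because $\D u(q)=0$. The component of $\xi$ along the geodesic is a constant $\lambda\ge\frac12$, so $u/t_0=|\xi|\ge\frac12$. By Step 3, the Jacobi operator, written in a parallel normal frame, is then uniformly bounded. Its trace is $3t_0^2\to0$.

Along a subsequence these operators converge weakly-$*$ in $L^\infty(0,8)$ to a symmetric trace-free matrix function $\mathcal R$, and solutions of the Jacobi equations with convergent initial data converge in $C^1$. By the choice of $\theta$, the limit solution $\mathcal J$ with $\mathcal J(0)=0$ and $\mathcal J'(0)=I$ has $\det\mathcal J=r^3$. The symmetric matrix $H=\mathcal J'\mathcal J^{-1}$ thus satisfies $\tr H=3/r$ and $H'+H^2+\mathcal R=0$. Taking the trace gives $\tr H^2=3/r^2$, so $H=I/r$ and $\mathcal R=0$.

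It follows that $|\xi|\to1$ uniformly on $[0,8]$. Since $d\tau/dr=\lambda/|\xi|^2$, we get $\tau(8)\ge4-o(1)>\pi/\kappa$. But $8t_0<1<\ell(\theta)$, so the geodesic is still in the slab at that time. This contradiction completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Amb} L.~Ambrozio, \emph{On static three-manifolds with positive scalar curvature}, J. Differential Geom. \textbf{107} (2017), 1--45.

\bibitem{And} B.~Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem{Bes} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BM} S.~Borghini and L.~Mazzieri, \emph{Monotonicity formulas for static metrics with non-zero cosmological constant}, arXiv:1605.04578.

\bibitem{BM1} S.~Borghini and L.~Mazzieri, \emph{On the mass of static metrics with positive cosmological constant -- I}, Classical Quantum Gravity \textbf{35} (2018), 125001; arXiv:1710.10990.

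\bibitem{BM2} S.~Borghini and L.~Mazzieri, \emph{On the mass of static metrics with positive cosmological constant -- II}, Comm. Math. Phys. \textbf{377} (2020), 2079--2158; arXiv:1711.07024.

\bibitem{BGH} W.~Boucher, G.~W.~Gibbons and G.~T.~Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D \textbf{30} (1984), 2447--2451.

\bibitem{BE} J.-P.~Bourguignon and J.-P.~Ezin, \emph{Scalar curvature functions in a conformal class of metrics and conformal transformations}, Trans. Amer. Math. Soc. \textbf{301} (1987), 723--736.

\bibitem{BL} K.~Broder and R.~A.~Lafuente, \emph{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.

\bibitem{Cal} E.~Calabi, \emph{An extension of E.~Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. \textbf{25} (1958), 45--56.

\bibitem{CMM} G.~Catino, C.~Mantegazza and L.~Mazzieri, \emph{A note on Codazzi tensors}, Math. Ann. \textbf{362} (2015), 629--638.

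\bibitem{CD} X.~Chen and C.~Dong, \emph{Einstein metrics with torus symmetry on $S^4$ and $\R^4$}, arXiv:2610.12210.

\bibitem{Far} R.~Rocha de Farias, \emph{Area-minimizing surfaces and the rigidity of three-dimensional electrostatic systems}, arXiv:2611.32478.

\bibitem{LR} P.~G.~LeFloch and L.~Rozoy, \emph{Existence of static axisymmetric solutions to the Einstein equations}, arXiv:2610.34555.

\bibitem{LS} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{McC} S.~McCormick, \emph{Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

\bibitem{MzH} H.~M\"uller zum Hagen, \emph{On the analyticity of static vacuum solutions of Einstein's equations}, Proc. Cambridge Philos. Soc. \textbf{67} (1970), 415--421.

\bibitem{Ozu} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

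\bibitem{Rei} R.~C.~Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{Rob} D.~C.~Robinson, \emph{A simple proof of the generalization of Israel's theorem}, Gen. Relativity Gravitation \textbf{8} (1977), 695--698.

\bibitem{Shen} Y.~Shen, \emph{A note on Fischer--Marsden's conjecture}, Proc. Amer. Math. Soc. \textbf{125} (1997), 901--905.

\end{thebibliography}

\end{document}
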